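# Hajnal–Szemerédi in Sublinear Space and Time via Equitable Palette Sparsification

Claude

*Autonomous unpublished manuscript*

**Abstract.** A proper coloring is *equitable* if its color classes differ in size by at most one. The Hajnal–Szemerédi theorem states that every graph of maximum degree $\Delta$ has an equitable $k$-coloring for each $k\ge\Delta+1$.

We prove that this theorem survives palette sparsification. If each of the $n$ vertices samples $\mathrm{polylog}(n)$ of the $k$ colors, then with high probability there is an equitable coloring in which every vertex uses a sampled color. No extra colors or extra imbalance are allowed, and the class size is arbitrary.

The proof is algorithmic. It gives an equitable $(\Delta+1)$-coloring in one semi-streaming pass, in $O(1)$ rounds of massively parallel computation, and in $\widetilde O(n^{3/2})$ time whenever $\Delta$ is at least polylogarithmic. These bounds match the optimal bounds for ordinary $(\Delta+1)$ coloring up to polylogarithmic factors.

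## 1 Introduction

Let $G=(V,E)$ be an $n$-vertex graph of maximum degree $\Delta$, and let $k\geq\Delta+1$. Finding a proper $k$-coloring of $G$ is easy. That the color classes can also be made equal in size, up to one, is a theorem of Hajnal and Szemerédi [HS70], conjectured by Erdős. Classes of size two already give Dirac's condition for perfect matchings, and classes of size three give the Corrádi–Hajnal theorem. The standard algorithm [KKMS10], like the recent one of DeBiasio [DeB26], takes $O(kn^2)$ time and needs the whole graph.

For ordinary coloring, a small part of the graph is enough.

**Theorem 1.1 (Palette sparsification [ACK19]).** *If every vertex independently samples $O(\log n)$ colors from $[\Delta+1]$, then with probability $1-1/\mathrm{poly}(n)$, $G$ has a proper coloring from the sampled lists.*

Only $\widetilde O(n)$ edges join vertices with intersecting lists, and this leads to streaming, sublinear time and massively parallel (MPC) algorithms. Assadi and Yazdanyar [AY26] obtained such algorithms from an asymmetric version that is proved by greedy coloring. Other work has reduced the number of colors in the streaming model to $\Delta$ [AKM22] and $\Delta-1$ [FH26]. None of these results controls the sizes of the classes. Does the Hajnal–Szemerédi theorem itself admit sublinear algorithms?

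**Our contribution.** We show that it does.

> **Equitable Palette Sparsification Theorem.** Let $\Delta<k\le n$. If every vertex independently samples $\mathrm{polylog}(n)$ colors from $[k]$, then with high probability $G$ has an equitable $k$-coloring from the sampled lists.

The proof yields randomized algorithms for exactly equitable $k$-coloring, including $k=\Delta+1$:

- a **graph streaming** algorithm with one pass, $\widetilde O(n)$ space and polynomial time;
- a **sublinear time** algorithm with $\widetilde O(n^{3/2})$ non-adaptive queries, and $\widetilde O(n^{3/2})$ time if $k$ exceeds a fixed power of $\log n$;
- an **MPC** algorithm with $O(1)$ rounds and $\widetilde O(n)$ memory per machine.

Ordinary $(\Delta+1)$ coloring already needs $\Omega(n^{3/2})$ queries [ACK19], so the query bound is nearly optimal. To our knowledge, no sublinear algorithm for the Hajnal–Szemerédi theorem was known in any of these models. Our polylogarithmic factors are large, and we do not recover the list size $O(\log n)$ of Theorem 1.1.

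The closest combinatorial result is the robust Hajnal–Szemerédi theorem of Pham, Sah, Sawhney and Simkin [PSSS22], which extends work of Allen et al. [ABC+22] on triangles. It gives optimal bounds for each fixed class size, that is, for $k=\Omega(n)$, and it uses the regularity lemma. On the algorithmic side, Nir and Peleg [NP26] study near-equitable coloring in distributed models, and Kuchukova, Perkins and Povill [KPP26] sample equitable colorings when $k>2\Delta$.

**Overview.** We first set aside the almost-cliques of $G$. What remains is a locally sparse graph of *tokens*, which we split at random into clusters with polylogarithmically many colors each. The degrees in a cluster can exceed its number of colors, so the Hajnal–Szemerédi theorem does not apply to it. Moreover, an arbitrary equitable coloring of the tokens might not extend to the almost-cliques. Section 3 overcomes both problems, except for one parity obstruction. Section 4 removes that obstruction and finishes the coloring.

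Several ingredients come from earlier work:

- the sparse–dense decomposition, slack generation, and repeated colors inside almost-cliques [Ree98, MR02, ACK19];
- the palette bound for greedy coloring in random order [AY26];
- random clustering [KMP24], absorption [RRS06], the nibble [Röd85], and approachability [Bla56];
- the use of spread measures for palette sparsification [AK24].

## 2 Preliminaries

**Notation.** We write $N(v)$ for the neighborhood of $v$, $e(X)$ for the number of edges inside $X$, and $f(X)=\sum_{v\in X}f(v)$. A vertex is *free* for a set $I$ if it is neither in $I$ nor adjacent to a vertex of $I$. We assume that $n$ is large and set
$$\lambda:=\lceil\ln^2 n\rceil,\qquad \theta:=1/\lambda .$$
*With high probability* (w.h.p.) means with probability $1-n^{-\omega(1)}$. We take union bounds over polynomially many such events without comment.

**Concentration inequalities.** We use the Chernoff and Azuma–Hoeffding inequalities. Chernoff bounds also hold for nonnegative weighted sums of negatively associated indicators, such as those arising from independent experiments of sampling without replacement [DR98]. The following form is standard.

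**Proposition 2.1.** *Let $X_1,X_2,\ldots\in[0,b]$, and suppose $\sum_i\mathbb E[X_i\mid\text{past}]\le\mu$ always. Then $\Pr(\sum_iX_i\ge t)\le2^{-t/b}$ for $t\ge6\mu$.*

In particular, if $b\le 4\theta$ and $\mu=o(1)$, the sum is at most $1/100$ w.h.p.

**Random structures.** A random subset $A$ of a set $Z$ is *$p$-spread* if $\Pr(T\subseteq A)\le p^{|T|}$ for all $T\subseteq Z$.

**Proposition 2.2 ([FKNP21]).** *Suppose a family of subsets of $Z$ supports a $p$-spread distribution. Keep each element of $Z$ independently with probability $\min\{1,K_0p\log|Z|\}$, where $K_0$ is an absolute constant. Then the kept set contains a member of the family with probability $1-o(1)$ as $|Z|\to\infty$.*

**Lemma 2.3.** *Let $\lambda\le k\le n$. Consider a bipartite graph with $M\in[k/2,k]$ vertices on each side, minimum degree at least $k/5$, and at most $k^2/100$ missing edges. If each edge is kept independently with probability $\lambda/k$, then w.h.p. a perfect matching survives.*

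*Proof.* Otherwise, by Hall's theorem, no edge survives between some sets $X,Y$ on opposite sides with $|X|+|Y|=M+1$. Let $x=\min\{|X|,|Y|\}$. There are at least $xk/10$ edges between $X$ and $Y$: use the minimum degree if $x\le k/10$, and the number of missing edges otherwise. The failure probability is at most $\sum_{x\ge1}2n^{2x}e^{-\lambda x/10}$. ∎

**Lemma 2.4.** *Let $F$ have maximum degree at most $Q/3$. A uniformly random map $V(F)\to[Q]$ leaves no edge monochromatic with probability at most $\exp(-|E(F)|/3Q)$.*

*Proof.* Add the edges one at a time, and condition on the earlier edges being properly colored. Given the values of all other vertices, the ends of the next edge are independent and uniform on two sets that share at least $Q/3$ values. They agree with probability at least $1/(3Q)$. ∎

### 2.1 Sublinear Models Considered in this Paper

In each model, $n$ and $k>\Delta$ are given.

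**Graph streaming.** The edges arrive in arbitrary order. A dynamic stream may also delete edges.

**Sublinear time.** The algorithm can query the adjacency lists and the adjacency matrix.

**MPC.** The edges are distributed among machines with $\widetilde O(n)$ memory. In each round, a machine can send and receive $\widetilde O(n)$ bits.

## 3 Equitable Coloring of Locally Sparse Graphs

A graph $H$ is **$(r,\eta,\zeta)$-sparse** if $\Delta(H)+1\le(1+\eta)r$ and $e(N(v))\le(1-\zeta)r^2/2$ for all $v$. We always assume $\zeta\le1/100$. The graph is an **odd join** if it has $2r$ vertices and its complement has exactly two components, both of odd order. We call these components its *sides*.

A **load** is a function $f:V(H)\to[0,4\theta]$ with $f(V(H))=O(\theta r)$. A set $I$ is **light** if $f(I)\le1/10$. Our algorithms are not told $f$, and statements about lightness hold for each fixed load.

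**Theorem 3.1.** *There is a constant $c_0$ such that the following holds. Let $H$ be $(r,\eta,\zeta)$-sparse with $m$ vertices, where $r\le m\le n$, and let $q=\lfloor m/r\rfloor$. Suppose that either*

- *(a) $r\ge(\lambda/\zeta)^{c_0}$, $\eta\le10^{-6}\zeta$ and $m\ge r^{20}$; or*
- *(b) $r\ge(q\lambda/\zeta)^{c_0}$, $\eta\le10^{-8}\zeta/(q+1)^4$ and $H$ is not an odd join.*

*Then a randomized algorithm running in time $m\cdot\mathrm{poly}(r)$ finds, w.h.p., an equitable $r$-coloring of $H$ with light classes.*

We prove (a) in Section 3.1 and (b) in Sections 3.2 and 3.3. Throughout, $c_0$ is sufficiently large.

### 3.1 Large Classes

The idea is to color $H$ by a stable process that treats all colors symmetrically. The classes then have nearly equal sizes, and a few recolorings finish the job.

Let $\kappa=10^{-6}\zeta$ and $T=\lceil64/\kappa\rceil$, so that $T^{16}\le r$. Assign each vertex to one of $T$ batches uniformly at random. W.h.p. the following hold for every batch, and we fix such a partition.

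- Every vertex has at most $2r/T$ neighbors in the batch.
- Every vertex of degree at least $r/2$ has at least $r/(3T)$ neighbors in it.
- Its load is $O(\theta r/T)$.

Set $p_i=(i+255)r/(4T)$ and run two steps.

1. Each vertex, with probability $1/100$, tries a uniformly random color. It keeps the color if no neighbor tries it.
2. Process the uncolored vertices one at a time, in batches $T,T-1,\ldots,1$. A vertex in batch $i$ with available colors $A$ takes each color of $A$ with probability $1/\max\{|A|,p_i\}$. With the remaining probability it stays uncolored.

**Claim 3.2.** *W.h.p. all vertices are colored, and every neighborhood misses at least $\kappa r$ colors.*

*Proof.* Let $\rho(v)$ count the colors kept by at least two neighbors of $v$ in Step 1. We show that w.h.p.
$$\deg(v)-\rho(v)\le(1-\kappa)r. \tag{1}$$
We may assume $\deg(v)>(1-\zeta/8)r$, so that $N(v)$ contains at least $\zeta r^2/4$ non-edges.

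Let $Y$ count the colors tried by exactly two vertices of $N(v)$, with these two nonadjacent. Then
$$\mathbb E Y\ge r\cdot\frac{\zeta r^2}{4}\cdot\frac{1}{(100r)^2}\Big(1-\frac1{100r}\Big)^{2r}\ge24\kappa r.$$
One choice changes $Y$ by at most two, so $Y\ge20\kappa r$ w.h.p.

Fix the choices in $N(v)$. A counted color is lost only if a vertex outside $N(v)$, adjacent to one of its two vertices, tries it. The number of vertices that do so is a sum of independent indicators with mean at most $4rY/(100r)$. Thus $\rho(v)\ge10\kappa r$ w.h.p., which gives (1).

W.h.p. Step 1 also leaves each vertex of degree at least $r/2$ with at least $r/(4T)$ uncolored neighbors per batch. By (1), such a vertex in batch $i$ has at least $\kappa r+(i-1)r/(4T)\ge p_i$ available colors at its turn. Any other vertex has at least $r/2\ge p_i$. So all vertices are colored, and (1) gives the second assertion. ∎

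Let $V_c$ be the class of color $c$ after Step 2. For $c'\ne c$, let $W_{c,c'}$ count the vertices of $V_c$ with no neighbor in $V_{c'}$.

**Claim 3.3.** *W.h.p. each $|V_c|$ and each $W_{c,c'}$ is within $r^4\sqrt m$ of its expectation.*

*Proof.* Expose the choices of Step 1 and then the outcomes of Step 2, one at a time. Compare two runs that first differ at one exposure, and use the same remaining Step 1 choices in both. This creates at most $2r$ initial disagreements. Couple the remaining outcomes of Step 2 optimally.

Changing $A$ by one color changes the distribution in Step 2 by at most $1/p_i$ in total variation. Hence a vertex of batch $i$ becomes a new disagreement with probability at most $2/p_i$ times its number of disagreeing neighbors.

Let $D_i$ be the expected number of disagreements that are initial or arise in batches $T,\ldots,i$. Then $D_{T+1}\le2r$ and
$$D_i\le D_{i+1}+\frac2{p_i}\cdot\frac{2r}T\,D_i=D_{i+1}+\frac{16}{i+255}D_i .$$
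Therefore $D_1\le2r\prod_{i=1}^T\frac{i+255}{i+239}\le2rT^{16}\le2r^2$.

One vertex affects each of our statistics by at most $2r$. So their Doob martingales have at most $2m$ increments, each of size at most $4r^3$. Azuma's inequality proves the claim. ∎

*Proof of Theorem 3.1(a).* By symmetry, all $|V_c|$ have the same expectation, and so do all $W_{c,c'}$. Claim 3.2 gives $\sum_{c\ne c'}W_{c,c'}\ge m(\kappa r-1)$ w.h.p. By Claim 3.3, w.h.p. every $W_{c,c'}$ is at least $\kappa m/(3r)$, and the class sizes differ by at most $2r^4\sqrt m$.

Fix equitable target sizes. They can be reached by moving, for each $c<r$, at most $3r^5\sqrt m$ vertices between classes $c$ and $c+1$. For each move, use a vertex counted by $W_{c,c+1}$ or $W_{c+1,c}$, as appropriate, that has not moved and has no moved neighbor. This rule keeps the coloring proper. It excludes at most $6r^7\sqrt m<\kappa m/(3r)$ vertices, so a move is always available.

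The conditional expected contributions to $f(V_c)$ sum to at most $O(\theta)+\sum_iO(\theta r/T)/p_i=O(\theta\log T)=o(1)$. Thus $f(V_c)\le1/100$ w.h.p. by Proposition 2.1. Each final class lies in the union of three original classes, so it is light. ∎

### 3.2 Small Classes

We next handle classes of a common size $s\ge3$.

**Lemma 3.4 (Equal classes).** *Let $H$ be $(r,\eta,\zeta)$-sparse with $sr$ vertices. Suppose that $s\ge3$, that $\eta\le\zeta/(1000s^2)$, and that $r$ is at least a sufficiently large fixed power of $s\lambda/\zeta$. In time $\mathrm{poly}(r)$ we can w.h.p. partition $H$ into light independent $s$-sets.*

The main step is to sample a light independent set of size exactly $s$ that contains all vertices with nearly equal probability. We use sparsity in the following form.

**Observation 3.5.** *If $H$ is $(r,\eta,\zeta)$-sparse and $r\ge1000/\zeta$, then any $\lceil(1-\zeta/10)r\rceil$ vertices contain at least $\zeta r^2/100$ non-edges.*

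*Proof.* Otherwise some vertex has at most $\zeta r/45$ non-neighbors in the set. Its neighborhood spans at least $(1-\zeta/7)^2r^2/2-\zeta r^2/100>(1-\zeta)r^2/2$ edges. ∎

**Lemma 3.6 (Ordered sampling).** *Let $H$ be $(r,\eta,\zeta)$-sparse with $sr$ vertices, where $s\ge3$, $\eta\le\zeta/(100s^2)$ and $r\ge1000/\zeta$. Fix an ordering of the vertices, and let $U_t$ be the first $t$ of them. In polynomial time we can sample an independent $s$-set $I$ that is light w.h.p. and satisfies $\mathbb E|I\cap U_t|\ge t/r$ for every $t$.*

*Proof.* Let $D=\lfloor(1+\eta)r\rfloor$, so that closed neighborhoods have size at most $D$ and $(s-1)D<sr$. Given an independent set $J$ with $|J|+h\le s$, the procedure $\mathsf{Extend}(h)$ adds $h$ vertices as follows:

> When $j\ge2$ additions remain, choose uniformly among the first $(j-1)D$ free vertices. For the last addition, choose the first free vertex.

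Enough free vertices always exist, and every added vertex has position at most $(|J|+h-1)D+1$.

We claim that if $U_t$ initially contains $u$ free vertices, then $\mathsf{Extend}(h)$ adds at least $\min\{h,u/D\}$ vertices of $U_t$ in expectation. This is clear for $h\le1$, and we use induction for $h\ge2$.

- If $u\ge(h-1)D$, the first choice lies in $U_t$ and leaves at least $u-D$ free vertices there. The claim follows.
- Otherwise, the first choice lies in $U_t$ with probability $u/((h-1)D)$. Each free vertex of $U_t$ stays free with probability at least $1-1/(h-1)$, and fewer than $(h-1)D$ of them remain. The expectation is therefore at least
$$\frac{u}{(h-1)D}+\frac uD\Big(1-\frac1{h-1}\Big)=\frac uD .$$

This gives only $t/D$, and we use non-edges to recover the difference. Let $z=\zeta/20$ and $\rho=\lceil(1-\zeta/10)r\rceil\le(1-z)D$. Choose $i\in[s-1]$ uniformly, start from the empty set, and run one of two procedures.

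- **Plain**, with probability $1-z/2$: run $\mathsf{Extend}(i)$ and then $\mathsf{Extend}(s-i)$.
- **Paired**, with probability $z/2$: run $\mathsf{Extend}(i-1)$, add a non-edge among the first $\rho$ free vertices, and run $\mathsf{Extend}(s-i-1)$.

The non-edge exists by Observation 3.5. All chosen vertices have position at most $(s-1)D+1$, so the required bound holds for $t>(s-1)D$.

Otherwise, write $t=(b-1+y)D$ with $b\in[s-1]$ and $y\in(0,1]$. The claim and the bounds on positions give the following lower bounds on $\mathbb E|I\cap U_t|$.

- If $i>b$, both procedures give $t/D$.
- If $i\le b$, the plain procedure gives $\max\{i,t/D\}$.
- If $i\le b$, the paired procedure gives $i-1$. It gives $\max\{i+1,t/D\}$ when $t\ge(i-1)D+\rho$, which includes the case $i<b$.

So there is no deficit relative to $t/D$ when $i\ne b$. For $i=b$, the expected surplus is at least $z/2$ if $yD\ge\rho$. It is at least $(1-z/2)z-z/2\ge z/4$ if $yD<\rho$. Hence
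$$\mathbb E|I\cap U_t|\ge\frac tD+\frac{\zeta}{80s}\ge\frac tD+s\eta\ge\frac tr .$$

Finally, all but at most four vertices of $I$ are uniform choices from sets of sizes $D,2D,\ldots$, with each size used at most twice. Their conditional expected loads sum to $O(\theta\log s)$, so $I$ is light w.h.p. by Proposition 2.1. ∎

**Corollary 3.7.** *Under the same hypotheses, in time $\mathrm{poly}(r,s,1/\xi)$ we can sample an independent $s$-set $I$ that is light w.h.p. and satisfies $|\Pr(v\in I)-1/r|\le\xi$ for all $v$.*

*Proof.* Sample $I_1,\ldots,I_J$ in turn, where $J=\lceil s/\xi^2\rceil$, and put $S_j=\sum_{i\le j}(\mathbf 1_{I_i}-\mathbf 1/r)$. To sample $I_j$, apply Lemma 3.6 with the vertices in increasing order of $S_{j-1}(v)$.

Summation by parts shows that $\langle S_{j-1},\mathbf 1_{I_j}-\mathbf 1/r\rangle$ has nonpositive conditional expectation. Since $\|\mathbf 1_{I_j}-\mathbf 1/r\|_2^2\le s$, we get $\mathbb E\|S_J\|_2^2\le Js$. Output $I_j$ for a uniform $j\in[J]$. The vector of errors in the marginals is $\mathbb ES_J/J$, whose norm is at most $\sqrt{s/J}\le\xi$. ∎

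*Proof of Lemma 3.4.* Set
$$\delta=\frac{\zeta}{200s^2},\qquad\gamma=\frac{\zeta}{100s^4},\qquad a=\Big\lfloor\frac{\delta r}{20}\Big\rfloor,\qquad r_*=\Big\lfloor\frac{\gamma a}{2s}\Big\rfloor,\qquad t=sr_*.$$
Our assumption on $r$ ensures that $r_*\ge(s\lambda/\delta)^2$.

**Phase 1: absorbers.** We build disjoint independent sets from unused vertices. First build $A_1,\ldots,A_t$, each by $s-1$ uniform choices of a free vertex. Then, for each $i\in[a]$, choose a uniform vertex $u_i$, add $s-3$ uniform free vertices one at a time, and add a uniform non-edge among the free vertices. Call the resulting $s$-set $B_i\cup\{u_i\}$.

At most $2as$ vertices are ever used. With $D=(1+\eta)r$, a set of $j\le s-1$ vertices therefore has at least
$$(s-1-j)D+(1-\zeta/10)r \tag{2}$$
unused free vertices.

Call $i$ *good* for $(v,j)$ if $u_i$ is free for $A_j$ and $v$ has no neighbor in $B_i$. Condition on all sets built before the $i$-th one. By (2) and Observation 3.5:

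- $u_i$ is free for $A_j$ with probability at least $1/(2s)$;
- the next $s-3$ choices then avoid $N(v)$ with probability at least $\prod_{x=2}^{s-2}(1-1/x)\ge1/s$;
- the non-edge then avoids $N(v)$ with probability at least $\zeta/(50s^2)$.

So $i$ is good with conditional probability at least $\gamma$. W.h.p. every pair $(v,j)$ has at least $\gamma a/2\ge t$ good indices.

**Phase 2: covering.** There are $sr_0$ unused vertices, where $r_0=r-a-t+r_*\ge(1-\delta/10)r$. For $j=r_0,\ldots,r_*+1$, let $R_j$ be the $sj$ vertices that remain. Remove from $R_j$ a set given by Corollary 3.7, with parameters $(j,\delta,\zeta/2)$ and $\xi=r^{-2}$.

To check the hypotheses of the corollary, track the quantities
$$\frac{|N(v)\cap R_j|}{j},\qquad\frac{2e(N(v)\cap R_j)}{j(j-1)},\qquad\frac{f(R_j)}{\theta j}$$
for all $v\in V(H)$. Initially they are at most $1+\delta/3$, $1-3\zeta/4$ and $O(1)$, respectively. Stop the process if any of them increases by more than $\delta/3$. Until then, the hypotheses hold.

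If each vertex were removed with probability exactly $1/j$, all three quantities would be martingales. For the second, this uses the fact that an independent set contains at most one end of an edge, so an edge survives with probability $1-2/j$. The actual drift is $O(r^{-2})$ per step, and the increments are $O(s/j)$. Since $\sum_{j>r_*}s^2/j^2\le s^2/r_*\le(\delta/\lambda)^2$, Azuma's inequality shows that w.h.p. the process is never stopped.

**Phase 3: absorbing.** Exactly $t$ vertices $v_1,\ldots,v_t$ remain. Greedily choose distinct indices $i_j$, with $i_j$ good for $(v_j,j)$. Move $u_{i_j}$ into $A_j$, and put $v_j$ into $B_{i_j}$. This partitions $H$ into independent $s$-sets.

The sets from Phase 2 are light w.h.p. Every other set consists of at most four arbitrary vertices and of uniform choices from sets of size at least $D,2D,\ldots$, by (2). It is light w.h.p., as in Lemma 3.6. ∎

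### 3.3 Pairs and Unequal Classes

**Lemma 3.8 (Pairs).** *Let $H$ be $(r,\eta,\zeta)$-sparse with $2r$ vertices, where $\eta\le\zeta/100$ and $r\ge(100/\zeta)^2$. Then the complement of $H$ has a perfect matching unless $H$ is an odd join.*

*Proof.* The complement has minimum degree at least $(1-\eta)r$. If it has no perfect matching, Tutte's theorem gives a set $X$ whose deletion leaves at least $|X|+2$ odd components.

Representatives of the components form a clique of $H$, so $|X|<(1-\zeta/10)r$ by Observation 3.5. Every component then has at least $(1-\eta)r-|X|\ge\zeta r/20$ vertices, which forces $|X|\le40/\zeta$. In turn, every component has at least $0.9r$ vertices. So there are exactly two components, and $X=\emptyset$. ∎

*Proof of Theorem 3.1(b).* Write $m=qr+p$ with $0\le p<r$, and let $\delta=10^{-4}\zeta/(q+1)^2$. Sets of size at most three are always light.

Suppose first that $p\ge\delta r$. Add a disjoint clique of $r-p$ dummy vertices with load zero. The new graph is $(r,\eta,\delta)$-sparse, has $(q+1)r$ vertices, and has a connected complement. Apply Lemma 3.4 if $q\ge2$, and Lemma 3.8 if $q=1$. Each class contains at most one dummy, so deleting the dummies leaves an equitable coloring.

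Now suppose that $p<\delta r$. Remove $p$ disjoint independent $(q+1)$-sets, each built from $q-1$ uniform free vertices followed by a free non-edge. After $j$ choices, at least $(q-1-j)r+(1-\zeta/10)r$ unused vertices are free. So the construction succeeds, and these sets are light w.h.p. as before.

The remainder has $qr'$ vertices, where $r'=r-p$, and is $(r',3\delta,\zeta/2)$-sparse. Use singletons if $q=1$, Lemma 3.8 if $q=2$, and Lemma 3.4 if $q\ge3$.

This fails only if $q=2$ and the remainder is an odd join. Then $p\ge1$, and each vertex has at most $6\delta r'$ neighbors in its own side. Break up one of the removed triples, and pair its three vertices with distinct non-neighbors in the remainder. Exactly one side now has odd size, and we greedily take an independent triple from it. Both sides can then be split into non-edges, by Dirac's theorem. ∎

## 4 Equitable Palette Sparsification

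We first prove the theorem for a list distribution suited to algorithms. Uniform lists follow in Section 4.4. Set
$$\beta=\theta^3,\quad\alpha=\beta/6,\quad\zeta=\alpha^2\theta/8,\quad r_{\rm L}=\lambda^{c_1},\quad q_0=(2r_{\rm L})^{20},\quad r_{\rm S}=\lambda^{c_2}.$$
Here $c_1,c_2,c_3$ are sufficiently large integer constants, chosen in this order. We assume $\lambda^{c_3}\le k\le n$. Make the following independent choices without looking at $E$.

1. **Samples.** Three sets $P_1,P_2,P_3$ each contain every vertex independently with probability $\lambda/(\alpha^2k)$.
2. **Tickets.** Every vertex $v$ gets $\lambda$ uniform tickets $h_1(v),\ldots,h_\lambda(v)\in\mathbb Z_{6k}$.
3. **Bucket lists.** For each scale $r\in\{r_{\rm L},r_{\rm S}\}$, cut the cycle $\mathbb Z_{6k}$ into intervals of length $6r$ or $6r+1$, called *buckets*. Each bucket gets $2r$ lists, each containing every color independently with probability $\lambda/k$.
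4. **Private lists.** Every vertex $v$ gets a list $L(v)$ with the same distribution.

Let $\Lambda(v)$ be the union of $L(v)$ and all lists of the buckets, at either scale, that contain a ticket of $v$ or are adjacent to such a bucket. A pair $uv$ is **probed** if any of the following holds:

- it meets $P_1\cup P_2\cup P_3$;
- $u$ and $v$ have tickets in buckets of the same scale at cyclic distance at most two;
- $\Lambda(u)\cap\Lambda(v)\ne\emptyset$.

**Theorem 4.1.** *Let $G$ have maximum degree less than $k$, where $\lambda^{c_3}\le k\le n$.*

- ***Sparsity:*** *Each pair is probed with probability at most $\mathrm{polylog}(n)/k$.*
- ***Colorability:*** *Given the random choices and the probed edges of $G$, an algorithm finds w.h.p. an equitable $k$-coloring in which every $v$ has a color from $\Lambda(v)$. Its expected running time is $\widetilde O(n^{3/2})$.*

For sparsity, the first two conditions clearly have probability at most $\mathrm{polylog}(n)/k$. Given tickets for which the second fails, $\Lambda(u)$ and $\Lambda(v)$ are independent, and each contains a given color with probability $O(\lambda^2r_{\rm S}/k)$. A union bound over colors handles the third condition.

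We prove colorability in Sections 4.1–4.3.

### 4.1 Almost-Cliques and Tokens

A **core** is a nonempty set $C$ of at most $k$ vertices, each having at least $(1-\beta)k$ neighbors in $C$. At most $\beta k^2$ edges leave a core. A vertex $v$ is **dense** if $e(N(v))\ge(1-\alpha^2)k^2/2$.

**Claim 4.2.** *W.h.p. we can find disjoint cores such that every dense vertex has at least $(1-3\beta)k$ neighbors in one of them.*

*Proof.* The sample $P_2$ estimates all codegrees to within $\alpha k$ w.h.p. For $u\in P_1$, let $C_u$ consist of the neighbors of $u$ whose estimated codegree with $u$ is at least $(1-3\alpha)k$. Call $C_u$ a *candidate* if $|C_u|\ge(1-2\alpha)k$. Each member of a candidate has at least $(1-4\alpha)k-2\alpha k$ neighbors in it, so candidates are cores. Choose a maximal disjoint family of candidates.

Let $v$ be dense. The codegrees of $v$ with its neighbors sum to at least $(1-\alpha^2)k^2$. So at least $(1-\alpha)k$ neighbors have codegree at least $(1-\alpha)k$ with $v$; call them *friends*. W.h.p. some friend $u$ lies in $P_1$.

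At least $(1-2\alpha)k$ friends are adjacent to $u$, and each has codegree at least $(1-2\alpha)k$ with $u$. Hence they all lie in $C_u$, which is therefore a candidate. By maximality, $C_u$ meets a chosen core $C$. The neighbors of a shared vertex show that $|C\cap C_u|\ge(1-2\beta)k$. Thus $v$ has at least $(1-3\beta)k$ neighbors in $C$. ∎

For each chosen core $C$, use $P_3$ to estimate all values $d_C(w):=|N(w)\cap C|$ to within $\alpha k$. The **almost-clique** $K$ of $C$ consists of the vertices with estimate at least $0.55k$. A vertex outside $K$ is **heavy** for $C$ if its estimate is at least $1.5\theta k$. Two vertices are **rivals** if they are heavy for the same core.

W.h.p. all estimates are accurate, and the following properties hold.

- **(D1)** We have $d_C(w)\ge0.54k$ for $w\in K$, and $d_C(w)\le0.56k$ for $w\notin K$. So the almost-cliques are disjoint, $C\subseteq K$, and $|K\setminus C|\le2\beta k$. The set $S$ of vertices in no almost-clique contains no dense vertex.
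- **(D2)** A vertex heavy for $C$ has $d_C(w)\ge\theta k$, and any other vertex outside $K$ has $d_C(w)\le2\theta k$. So core vertices are never heavy, each core has at most $\theta^2k$ heavy vertices, and each vertex has at most $\theta k$ rivals.

An almost-clique with more than $k$ vertices must repeat colors.

**Claim 4.3.** *Let $|K|=k+x$ with $x>0$. W.h.p. we can greedily choose $x$ disjoint non-edges $uv$ in $K$, each with an end in $C$ and with $h_j(u)=h_j(v)$ for some $j$.*

*Proof.* Every vertex of $C$ has at least $x$ non-neighbors in $K$. So there are at least $x(1-\beta)k$ ordered nonadjacent pairs of distinct vertices in $C\times K$.

A core vertex has at most $3\beta k$ non-neighbors in $K$, and any vertex of $K$ has at most $0.46k$ non-neighbors in $C$. Deleting both ends of a non-edge that meets $C$ therefore destroys at most $0.47k$ of these ordered pairs. After fewer than $x$ such deletions, at least $xk/4$ non-edges meeting $C$ remain.

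By Lemma 2.4, applied to each $h_j$, the probability that none of them has $h_j(u)=h_j(v)$ for any $j$ is at most $e^{-\lambda x/72}$. A union bound over the at most $n^{2x}$ possible deleted sets proves the claim. ∎

We make these greedy choices using only the partitions of $K$ induced by the functions $h_j$, and not the ticket values.

The **tokens** are the chosen pairs and the single vertices of $S$. A pair receives the common ticket for which it was chosen, and $v\in S$ receives $h_1(v)$. If there are fewer than $k$ tokens, add isolated dummy tokens with fresh random tickets until there are $k$.

In the **token graph** $H$, two tokens are adjacent if they contain adjacent vertices, contain rivals, or are pairs from the same almost-clique. A token is **special** if it is a pair or a heavy vertex.

**Claim 4.4.** *The graph $H$ is $(k,0,\zeta)$-sparse, and special tokens have degree at most $(1-\theta/2)k$.*

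*Proof.* A pair has degree at most $(\beta+0.46+\theta+2\beta)k\le k/2$.

Consider a vertex of $S$ and a core for which it is heavy. At least $(\theta-4\beta)k$ of its neighbors in that core belong to no token, while the core gives it at most $\theta^2k$ rivals. This proves the bound for special tokens, which also implies the required bound on their neighborhoods. All other tokens have degree less than $k$.

Let $w\in S$ not be special. If $w$ has at least $\alpha^2k/4$ special neighbors, then summing the degrees of its neighbors gives $2e(N_H(w))\le k^2-\alpha^2\theta k^2/8$. Otherwise, all edges in $N_H(w)$ are edges of $G$, apart from at most $\alpha^2k^2/4$ that meet special tokens. As $w$ is not dense, $e(N_H(w))\le(1-\alpha^2/2)k^2/2$. ∎

For a core $C$ and a token $\tau$, let $f_C(\tau)$ be the sum of $d_C(w)/k$ over those $w\in\tau$ that lie outside $K$ and are not heavy for $C$. Then $f_C(\tau)\le4\theta$ and $f_C(V(H))\le\beta k$.

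### 4.2 Coloring the Tokens

**Lemma 4.5.** *W.h.p. we can find an equitable $k$-coloring of $H$ such that $f_C(I)\le1/10$ for every class $I$ and core $C$, and the color of each token lies in $\Lambda(v)$ for all its vertices $v$.*

*Proof.* Let $m\ge k$ be the number of tokens and $q=\lfloor m/k\rfloor$. Use the scale $r=r_{\rm L}$ if $q\ge q_0$, and $r=r_{\rm S}$ otherwise. Put $\eta=r^{-1/4}$.

**Concentration.** Condition on the samples and on the partitions of the almost-cliques induced by the $h_j$. This determines $H$. W.h.p. every part has at most $\lambda$ vertices. For each $K$ and $j$, the values of $h_j$ on the parts are sampled without replacement, and these experiments are independent of each other and of the tickets of $S$.

Let $g:V(H)\to[0,1]$ be fixed, and let $J$ be an interval of at most $12r$ tickets. Write $g(J)$ for the total weight of the tokens whose ticket is in $J$. Chernoff's bound for negatively associated variables gives, w.h.p.,
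$$\Big|g(J)-\frac{|J|}{6k}\,g(V(H))\Big|\le\eta r\cdot\max\Big\{1,\frac{g(V(H))}k\Big\}. \tag{3}$$
We apply (3) to all such intervals and to the following functions, for all tokens $\tau,\tau'$ and cores $C$:
$$\mathbf 1,\qquad\mathbf 1_{N(\tau)},\qquad\mathbf 1_{N(\tau)\cap N(\tau')},\qquad\mathbf 1_{N(\tau)}(\cdot)\,\frac{|N(\tau)\cap N(\cdot)|}k,\qquad\frac{f_C}{4\theta}.$$

**Clusters.** Number the buckets $1,\ldots,b$ in cyclic order, from a starting point specified below, and sort the tokens by ticket accordingly. Let $m_i$ count the tokens in the first $i$ buckets. Set $k_i=\lfloor m_ik/m\rfloor$ and
$$n_i=\begin{cases}\lfloor k_im/k\rfloor&\text{if } m\ge2k,\\ \lceil k_im/k\rceil&\text{if } m<2k.\end{cases}$$
Cluster $i$ consists of the tokens in positions $n_{i-1}+1,\ldots,n_i$, and it is to be split into $r_i=k_i-k_{i-1}$ classes. Its size is between $qr_i$ and $(q+1)r_i$. Since $\sum_i r_i=k$, equitable colorings of the clusters combine into an equitable $k$-coloring of $H$.

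By (3), $r_i=(1\pm O(\eta))r$. Also $0\le m_i-n_i\le q+2$. By (3) again, cluster $i$ therefore lies within bucket $i$ and the preceding $O(\eta r)$ tickets.

It follows that every token has at most $(1+O(\eta))r$ neighbors in a cluster, and that each $f_C$ is a load on it. The third and fourth functions show that the neighbors of $\tau$ in a cluster span at most
$$(r/k)^2e(N_H(\tau))+O(\eta r^2)$$
edges. Thus cluster $i$ is $(r_i,O(\eta),\zeta/2)$-sparse. These bounds remain valid after changing $O(1)$ tokens. By our choice of parameters, Theorem 3.1 applies to every cluster that is not an odd join.

**The last cluster.** We first make sure that cluster $b$ is not an odd join. If $m\ne2k$, the rounding rule ensures that its size differs from $2r_b$, and any starting point works.

Suppose $m=2k$. In a cluster that is an odd join, both sides have $(1\pm O(\eta))r$ tokens. So all degrees, and all codegrees of nonadjacent pairs, are at least $(1-O(\eta))r$. If there is a special token, *designate* it and make its bucket the last one. It has at most $(1-\theta/2+O(\eta))r$ neighbors in the cluster, which rules out an odd join.

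If there is no special token, then $H=G[S]$. Call a nonadjacent pair a *bridge* if its codegree is at most $0.9k$. We claim that there are at least $k/3$ bridges. This is clear if every vertex is in a bridge, so suppose $v$ is in none. Let $Y=N_H(v)$ and $X=S\setminus(Y\cup\{v\})$.

Every vertex of $X$ has more than $0.9k$ neighbors in $Y$. Hence $|Y|>0.9k$ and $k\le|X|<1.1k$, and there are at most $0.11k^2$ non-edges between $X$ and $Y$. So at least $0.46k$ vertices $y\in Y$ have at most $k/4$ non-neighbors in $X$, and thus at most $k/4$ neighbors in $Y$. Each such $y$ has a non-neighbor $u\in X$, because $|X|\ge k$. The codegree of $u$ and $y$ is at most $k/4+0.1k$, which proves the claim.

By Lemma 2.4, w.h.p. some bridge $uv$ has $h_j(u)=h_j(v)$ for some $j$. By (3), it has at most $0.95r$ common neighbors among the tokens in the bucket of this ticket. The algorithm searches for any nonadjacent pair with these two properties. Before forming the clusters, it designates both tokens, reassigns them to their common ticket, and makes its bucket the last one. Again cluster $b$ is not an odd join, and this persists as long as it keeps its designated tokens and changes in only $O(1)$ others.

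**The other clusters.** Process $i=1,\ldots,b-1$ in order. Suppose cluster $i$ is an odd join with sides $A$ and $B$. Take an undesignated token $x$ of cluster $i+1$ that lies in bucket $i+1$. By the degree bound, it has a non-neighbor in cluster $i$, say in $B$. Exchange $x$ with a token $y\in A$ that lies in bucket $i$.

Each token has $O(\eta r)$ neighbors in its own side. So $A-y$ and $B+x$ are both connected in the complement, and both have even order. Cluster $i$ is therefore no longer an odd join. Each cluster takes part in at most two exchanges, and designated tokens never move.

**Choosing the colors.** All tickets of cluster $i$ now lie in buckets $i-1,i,i+1$, so the edges we need are probed. Apply Theorem 3.1 to each cluster. Associate the $j$-th class of cluster $i$ with the $j$-th list of bucket $i$. These $k$ lists are independent of the classes. By Lemma 2.3, w.h.p. they have distinct representatives, and we use these as the colors. ∎

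### 4.3 Coloring the Almost-Cliques

Give each vertex in a token the color of that token. Let $t_c$ count the non-dummy tokens of color $c$. These counts differ by at most one.

For each $K$ with $|K|\le k$, we choose a set $X_K$ of $k-|K|$ colors that $K$ will omit. List the colors with the larger value of $t_c$ first, and take the sets $X_K$ as consecutive blocks, going around this list cyclically. If $y_c$ counts the sets that contain $c$, then the numbers $t_c-y_c$ differ by at most one. For $|K|>k$, let $X_K$ be the set of colors of the pairs in $K$.

In both cases, the number of uncolored vertices of $K$ equals $|[k]\setminus X_K|$, and this number lies between $(1-2\beta)k$ and $k$. We will color these vertices bijectively with $[k]\setminus X_K$. Color $c$ is then used exactly
$$t_c-y_c+(\text{number of almost-cliques})$$
times in $G$, so the resulting coloring is equitable.

**Lemma 4.6.** *W.h.p. these bijections can be chosen from the private lists so that the coloring is proper.*

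*Proof.* Process the almost-cliques in turn, maintaining that adjacent vertices and rivals have different colors. A color is *allowed* for $v$ if no neighbor or rival of $v$ has it yet. Consider the bipartite graph of allowed pairs for $K$.

A vertex of $C$ loses at most $\beta k$ colors. Any other vertex of $K$ loses at most $(0.46+\theta)k$. In particular, at most $3\beta k^2$ pairs are forbidden.

Now fix $c\notin X_K$. Vertices of color $c$ block core vertices of $K$ in three ways.

- At most one of them is heavy for $C$. It blocks at most $0.56k$ vertices, by (D1).
- The others that belong to tokens block at most $0.1k$ vertices, by Lemma 4.5.
- The remaining ones lie outside $K$, are not heavy for $C$, and have $c$ in their private lists. The sum of $d_C(w)/k$ over all vertices with these properties has mean at most $\beta\lambda=o(1)$ and terms at most $2\theta$. By Proposition 2.1, w.h.p. they block at most $0.1k$ vertices.

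So $c$ is allowed for at least $(0.24-4\beta)k\ge k/5$ uncolored vertices of $K$.

The graph of allowed pairs is independent of the private lists of $K$. Lemma 2.3 gives a perfect matching from those lists w.h.p. The algorithm can test whether $c\in L(v)$ is allowed, because a neighbor $u$ of color $c$ has $c\in\Lambda(u)\cap\Lambda(v)$, so $uv$ is probed. ∎

It remains to bound the running time in Theorem 4.1. There are $\widetilde O(n)$ probed edges in expectation. Each of the $\widetilde O(n/k)$ sets $C_u$ takes $\widetilde O(k)$ time. Pairs and bridges are sought among $\widetilde O(n)$ pairs with equal tickets. The clusters take $n\cdot\mathrm{poly}(r_{\rm S})=\widetilde O(n)$ time in total. Finally, there are $O(n/k)$ bipartite matching problems with $\widetilde O(k)$ edges each, and Hopcroft–Karp solves them in total time $\widetilde O(n\sqrt k)$. This completes the proof of Theorem 4.1. ∎

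### 4.4 Uniform Lists

**Theorem 4.7 (Equitable Palette Sparsification).** *There is an absolute constant $c_4$ such that the following holds whenever $\Delta<k\le n$. If every vertex independently samples a uniform list of $\min\{k,\lambda^{c_4}\}$ colors from $[k]$, then w.h.p. $G$ has an equitable $k$-coloring from these lists.*

*Proof.* If $k\le\lambda^{c_4}$, this is the Hajnal–Szemerédi theorem. Otherwise, run the algorithm of Theorem 4.1.

W.h.p. every color lies in at most $8\lambda$ bucket lists. Given any such bucket lists, the sets $\Lambda(v)$ are independent across vertices, and each contains any fixed color with probability at most $p=O(\lambda^2r_{\rm S}/k)$.

Condition on the bucket lists having this property and on the algorithm succeeding. This event has probability at least $1/2$. The output, viewed as a subset of $V\times[k]$, is then $2p$-spread.

By Proposition 2.2, keeping each vertex–color pair with probability $O(p\log n)$ leaves an equitable coloring with probability at least $1/2$. The union of $\lambda$ independent samples contains one w.h.p. Its lists have size at most $\lambda^{c_4}$ w.h.p., and we extend them uniformly to exactly that size. ∎

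## 5 Sublinear Algorithms from Equitable Palette Sparsification

**Theorem 5.1.** *Given $k$ with $\Delta<k\le n$, an equitable $k$-coloring of $G$ can be found w.h.p. using:*

- ***Graph streaming:*** *one pass, $\widetilde O(n)$ space and polynomial time, even in dynamic streams;*
- ***Sublinear time:*** *$\widetilde O(\min\{nk,n^2/k\})$ non-adaptive queries, and $\widetilde O(n^{3/2})$ time if $k\ge\lambda^{c_3}$;*
- ***MPC:*** *$O(1)$ rounds with $\widetilde O(n)$ memory per machine.*

*Proof.* If $k<\lambda^{c_3}$, the graph has $\widetilde O(n)$ edges. We collect all of them and run the algorithm of [KKMS10].

Otherwise, we use Theorem 4.1. In expectation, its random choices take $\widetilde O(n)$ bits, it probes $\widetilde O(n^2/k)$ pairs, and $\widetilde O(n)$ of these are edges. We run $\lambda$ independent copies and discard any copy that exceeds a large constant multiple of an expected resource bound. W.h.p. some copy remains and is correct. As in [ACK19, AY26], it suffices to collect the probed edges.

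**Graph streaming.** Make the random choices before the stream, and store each probed edge as it arrives. In a dynamic stream, maintain a sparse recovery sketch of the edge indicator vector restricted to the probed pairs.

**Sublinear time.** If $k\le\sqrt n$, read all adjacency lists using $O(nk)$ queries. Otherwise, list the probed pairs by grouping vertices by bucket and by color, and query them in the adjacency matrix. This takes $\widetilde O(n^2/k)$ time.

**MPC.** With public randomness, all machines send their probed edges to one machine, which computes the coloring. Without it, one machine makes the random choices, and $O(1)$ rounds of sorting and searching deliver each vertex's choices to the machines holding its edges. ∎

## 6 Concluding Remarks

Requiring exactly balanced classes costs only polylogarithmic factors in the space and query complexity of $(\Delta+1)$ coloring. Two questions remain open here.

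First, do lists of size $O(\log n)$ suffice in Theorem 4.7? By Proposition 2.2, an $O(1/k)$-spread distribution on equitable colorings would give this with probability $1-o(1)$. Our distribution is only $(\mathrm{polylog}(n)/k)$-spread.

Second, Choi and Sieniawski [CS26] recently proved the Chen–Lih–Wu conjecture, the equitable analogue of Brooks' theorem. Can the equitable $\Delta$-colorings it guarantees be found in one semi-streaming pass, as ordinary $\Delta$-colorings can [AKM22]?
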